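\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tr}{{\rm Tr}\,}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\po}{\varphi_{\rm out}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\title{Local defects are neutral in the many-body Schr\"odinger theory\\ of the electron gas and of disordered crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

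\begin{document}
\maketitle

\begin{abstract}
We prove perfect screening of local defects for the full many-body Schr\"odinger Hamiltonian with Coulomb interaction in three dimensions. The results hold at every temperature $T\ge0$ and for defects of any strength, and assume no decay of correlations. In the homogeneous electron gas, the screened charge of an impurity at the centre of a large ball tends to zero, in mean square with respect to the density. For almost every background in a family of asymptotically constant ones, neutrality holds at distances that are independent of the size of the sample. In a crystal with point nuclei and an arbitrarily weak random charge background, every local defect is neutral on average over the disorder, even if the perfect crystal is an insulator.
\end{abstract}

\section{Introduction}

A charge placed in a solid displaces the surrounding electrons. One of the first things to know about a defect is whether the displaced charge compensates it exactly, so that no Coulomb field survives at large distances. In metals this is expected to be so. The assumption is behind Friedel's sum rule~\cite{Friedel} and much of the theory of alloys.

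For orbital-free models the question is settled. Lieb and Simon proved screening in the Thomas-Fermi theory of a homogeneous medium~\cite{LiebSimon}. Canc\`es and Ehrlacher~\cite{CE} showed that in the Thomas-Fermi-von Weizs\"acker (TFW) theory every local defect of every crystal is neutral: its total potential is square integrable. Nazar and Ortner later obtained exponential locality estimates~\cite{NO}.

In the reduced Hartree-Fock model the answer depends on the host. Defects in insulators~\cite{CDL} are only partially screened~\cite{CL}, whereas small defects are totally screened at positive temperature~\cite{Levitt}. Local perturbations of the free Fermi sea are studied in~\cite{FLLS}. In all these models the electrons see only a mean field, and the energy is convex.

Much less is known for the Schr\"odinger model that these theories approximate. The energy per unit volume has a limit for matter~\cite{LL}, jellium~\cite{LN}, crystals~\cite{Fefferman,HLS} and disordered crystals~\cite{BL}. The effect of one defect is far too small to be seen at that order, and its analysis is raised as an open problem in~\cite{HLS2}; see also the survey~\cite{Lewin}. Screening sum rules have been derived for classical and quantum systems under assumptions on the decay of correlations~\cite{BGLM,Martin}. Such decay is known for classical gases at weak coupling~\cite{BF,Imbrie}. It is not available for electrons in a solid, and it cannot be expected in a Wigner crystal. We know of no unconditional neutrality theorem for a defect in the many-body model.

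\medskip

This article proves three such theorems. They hold for ground states and for Gibbs states, with no smallness condition on the interaction or on the defect.
\begin{itemize}
\item In a crystal carrying a weak random charge background of amplitude $\varepsilon$, the averaged potential of a defect is square summable over the lattice. Its averaged charge within a distance $R$ is $O(\varepsilon^{-1}R^{-1/2})$, uniformly in the sample (Theorem~\ref{th:crystal}). This is a many-body counterpart of the main result of~\cite{CE}.
\item In a ball of radius $R$ of the homogeneous electron gas, without any disorder, the screened charge of a central impurity is $O(R^{-1/2+\delta})$ in mean square over any compact interval of positive densities (Theorem~\ref{th:ball}).
\item If the background of the electron gas is given a random modulation which vanishes at infinity, then almost surely there is a thermodynamic limit in which the defect is neutral (Theorem~\ref{th:scales}).
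\end{itemize}
Each statement involves an average over the host or an exceptional set of hosts. We do not prove neutrality at every density. Nor do we prove it for perfect crystals, where it should fail for insulators, as it does in~\cite{CL}.

The three proofs follow one plan. The screened charge is the derivative of the formation energy of the defect with respect to a long-wavelength change of the host. If the defect kept a net charge, this derivative would be large. But the formation energy is bounded uniformly in the host and in the volume, so the derivative has to be small on average. For the electron gas we remove the cancellations in this average by letting the electrons move with the background.

Several ingredients have well-known ancestors. Playing a bounded energy difference against its derivatives with respect to the disorder is the idea of Aizenman and Wehr~\cite{AW}, used for quantum systems in~\cite{GAL}. Screening on average by localized electrons is predicted in the physics literature~\cite{SE,MP}. Differentiating the energy of jellium with respect to its background goes back to Budd and Vannimenus~\cite{BV}, and transporting charges is a standard tool for classical Coulomb gases~\cite{LS}. The auxiliary bound on the potential combines the energy-entropy balance inequality~\cite{BR} with mean value arguments, in the spirit of those used for classical gases in~\cite{Thoma}. Related local estimates for ground states of molecules were obtained by other means in~\cite{OAI}; we do not use them.

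\medskip

Section~\ref{sec:model} describes the model and states the auxiliary bounds. Section~\ref{sec:crystals} defines the charge of a defect and contains the main results, first for crystals (Section~\ref{sec:disorder}) and then for homogeneous hosts (Section~\ref{sec:HEG}). The proofs are in Section~\ref{sec:proofs}.

\section{The many-body Schr\"odinger model}
\label{sec:model}

A \emph{cell} is a cube $k+[0,1)^3$ with $k\in\Z^3$. A \emph{sample} $\Lambda$ is a finite union of cells, and $\Omega$ is its interior. We write $v(x)=|x|^{-1}$, $V_m=v\star m$, and $B_r(y)$ for the open ball, with $B_r=B_r(0)$. Given a positive measure $m$ carried by $\Lambda$ (the nuclei) and a real potential $W$, the Hamiltonian is
\begin{equation}\label{eq:H}
H(m,W)=\bigoplus_{N\ge0}\Big(\sum_{j=1}^N\big(-\kappa\Delta_j-V_m(x_j)+W(x_j)\big)+\sum_{i<j}v(x_i-x_j)\Big).
\end{equation}
It acts on the fermionic Fock space over $L^2(\Omega;\mathbb{C}^2)$, with Dirichlet boundary conditions. The constant $\kappa>0$ is arbitrary, so the choice of unit cells is no restriction. We assume that, for some $0<z\le1\le Z$,
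\begin{equation}\label{eq:hyp}
z\le m(\mathcal{C})\le Z\quad\mbox{for each cell }\mathcal{C}\subset\Lambda,\qquad \sup_y\|W\|_{L^2(B_1(y))}\le Z .
\end{equation}
Point nuclei are allowed, and no periodicity is required.

Potentials that are uniformly locally square integrable are infinitesimally form bounded with respect to $-\Delta$, with constants depending only on the local norm. Hence $H$ is well defined by its quadratic form and is bounded below by $\sum_j(-\kappa\Delta_j/2-C_\Lambda)$. By the Pauli principle it has compact resolvent, and $\tr e^{cN-H/T}<\infty$ for all $c,T>0$. This justifies the summations over eigenstates made below.

At temperature $T\ge0$ the free energy is
\begin{equation}\label{eq:G}
G(m,W)=\min_{\Gamma\ge0,\ \tr\Gamma=1}\big\{\tr(H\Gamma)+T\,\tr(\Gamma\log\Gamma)\big\}.
\end{equation}
An \emph{equilibrium state} is a minimizer commuting with the particle number. It is the Gibbs state if $T>0$, and a mixture of ground states if $T=0$. We write it as $\Gamma=\sum_kp_k|\Psi_k\rangle\langle\Psi_k|$, where $H\Psi_k=E_k\Psi_k$ and each $\Psi_k$ has a definite number of electrons. Expectations in $\Gamma$ are denoted by $\av{\cdot}$. When $T=0$ and $H$ depends on parameters, any measurable choice of $\Gamma$ may be used, for instance the limit of the Gibbs states.

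Let $n=\sum_j\delta_{x_j}$ and $n(f)=\sum_jf(x_j)$. The electronic density is $\rho=\av n$. Fix a smooth radial probability density $\eta$ that is positive on $B_1$ and zero elsewhere, and set
$$
h=v\star\eta,\qquad v_0=v-h,\qquad \psi=h\star(m-n).
$$
By Newton's theorem, $v_0\ge0$ and $v_0=0$ outside $B_1$. For each $y$, the smeared total potential $\psi(y)$ is a multiplication operator on Fock space. The local kinetic and repulsion energies are
$$
\cT(y)=\sum_kp_k\sum_i\int\1_{B_1(y)}(x_i)|\nabla_i\Psi_k|^2,\qquad
P(y)=\sum_{i\ne j}\frac{\1_{B_1(y)}(x_i)\1_{B_1}(x_i-x_j)}{|x_i-x_j|}.
$$

\begin{prop}\label{prop:bounds}
Let $\gamma>0$. There is a constant $C$, depending only on $\kappa,T,Z,\gamma$, such that under~\eqref{eq:hyp} every equilibrium state satisfies, for all $y\in\R^3$,
\begin{align}
\av{\psi(y)^2+n(B_1(y))^2+P(y)}+\cT(y)&\le Cz^{-\gamma},\label{eq:b1}\\
\big|h\star m(y)-V_\rho(y)\big|+\Big\langle\int_{B_1(y)}|V_{m-n}|^2\Big\rangle&\le Cz^{-\gamma}.\label{eq:b2}
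\end{align}
\end{prop}

The weak dependence on $z$ will let us treat a sample surrounded by vacuum.

\section{The many-body Schr\"odinger model for crystals}
\label{sec:crystals}

\subsection{Crystals with local defects}

We fix $T\ge0$ and a chemical potential $\mu\in\R$. A \emph{defect} is a finite signed measure $\nu$, with total variation $\|\nu\|\le Z$. This covers vacancies, interstitials, substitutions and displacements of finitely many nuclei. Let $G^\nu(m)$ and $\rho^\nu$ be the free energy and the density for $W=-\mu-V_\nu$. This potential satisfies~\eqref{eq:hyp} with a larger constant $Z$. The total charge of the defect and its potential are
$$
q^\nu=\nu-(\rho^\nu-\rho^0),\qquad \Phi^\nu=v\star q^\nu .
$$
A finite sample can store charge on its surface. Neutrality must therefore be tested by integrating $q^\nu$ against a wide cut-off function which equals one at the defect and vanishes at the surface.

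Using each of the two equilibrium states as a trial state for the other problem, we get
$$
-\int V_{\rho^\nu}\,d\nu\le G^\nu(m)-G^0(m)\le-\int V_{\rho^0}\,d\nu .
$$
So~\eqref{eq:b2} bounds the formation energy of the defect and the induced potential:
\begin{equation}\label{eq:formation}
\Big|G^\nu(m)-G^0(m)+\int h\star m\,d\nu\Big|\le Cz^{-\gamma}\|\nu\|,\qquad \|\Phi^\nu-V_\nu\|_{L^\infty}\le Cz^{-\gamma}.
\end{equation}

\subsection{Disordered host crystals}
\label{sec:disorder}

Let $m_0$ be a positive measure on $\R^3$ giving each cell a mass between $z$ and $Z$, for instance a periodic array of point nuclei. Let $\chi\ge0$ be bounded with compact support, and let $0<\varepsilon\le1$. The host is
\begin{equation}\label{eq:host}
m=m_0\1_\Lambda+\varepsilon\sum_{k\in\Z^3}\omega_k\chi_k,\qquad \chi_k=\chi(\cdot-k)\1_\Lambda .
\end{equation}
The $\omega_k$ are independent random variables in $[0,1]$. Their common density $w$ satisfies $\sqrt w\in H^1(\R)$; an example is $w(t)=2\sin^2(\pi t)\1_{[0,1]}(t)$. We denote their expectation by $\E$.

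\begin{thm}\label{th:crystal}
The following statements hold with constants independent of $\Lambda$, $\varepsilon$, $R$ and of the defect $\nu$.
\begin{enumerate}
\item The averaged potential of the defect is square summable:
\begin{equation}\label{eq:l2}
\sum_{k\in\Z^3}\Big|\int\chi_k\,\E\,\Phi^\nu\Big|^2\le C\varepsilon^{-2}\|\nu\|^2 .
\end{equation}
\item Let $\chi(x)=\prod_{i=1}^3(1-|x^i|)_+$ and $\zeta\in C^\infty_c(B_1)$. If $R\ge2$ and $B_{2R}\subset\Omega$, then
\begin{equation}\label{eq:neutral}
\Big|\int\zeta(x/R)\,\E\,q^\nu(dx)\Big|\le\frac{C_\zeta}{\varepsilon\sqrt R}.
\end{equation}
\item For this $\chi$, every increasing sequence of samples exhausting $\R^3$ has a subsequence along which $\E(\rho^\nu-\rho^0)$ converges vaguely. Every such limit $\delta\rho$ satisfies, for all $\zeta$ as above with $\zeta(0)=1$,
$$
\lim_{R\to\infty}\int\zeta(x/R)\,\delta\rho(dx)=\nu(\R^3).
$$
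\end{enumerate}
\end{thm}

\begin{remark}
A Coulomb tail $c/|x|$ with $c\ne0$ is not square summable, so~\eqref{eq:l2} excludes it for any shape $\chi\ne0$ of the random charges. The second statement needs a shape that reproduces affine functions, in order to pass from the potential on the random charges to the macroscopic potential. Screening sets in at the latest on the scale $\varepsilon^{-2}$. At that distance the potential of the bare disorder becomes of order one, which is the mechanism of nonlinear screening in compensated semiconductors~\cite{SE}.
\end{remark}

\subsection{The special case of homogeneous hosts}
\label{sec:HEG}

For the electron gas we obtain estimates in mean square, which leave no room for cancellations between different hosts. We begin with a perfectly uniform background.

Fix $0<r_1<r_2$. For a total charge $\cZ\ge r_2^{-3}$ and a Wigner-Seitz radius $r\in[r_1,r_2]$, let
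$$
m=\frac3{4\pi r^3}\,\1_{\{|x|<r\cZ^{1/3}\}},\qquad \Lambda=[-L,L)^3,\qquad L=\lceil3r_2\cZ^{1/3}\rceil .
$$
The box serves only to confine the electrons. The screened charge of the defect is
$$
\cQ_\cZ(r)=\int\Big(1-\frac{|x|^2}{r^2\cZ^{2/3}}\Big)_+q^\nu(dx).
$$

\begin{thm}\label{th:ball}
Let $\nu=Z_0\delta_0+\nu_1$, with $Z_0\in\R$ and $\nu_1\in C^\infty_c(\R^3)$. For each $\delta>0$ there is a constant $C$, independent of $\cZ$, such that
\begin{equation}\label{eq:ball}
\int_{r_1}^{r_2}|\cQ_\cZ(r)|^2\,dr\le C\cZ^{-1/3+\delta}.
\end{equation}
In particular $\cQ_\cZ\to0$ in measure, and $\cQ_{j^4}(r)\to0$ as $j\to\infty$ for almost every $r\in[r_1,r_2]$.
\end{thm}

\begin{remark}
In macroscopic electrostatics, a ball of permittivity $\epsilon_r$ would give $\cQ_\cZ\to\nu(\R^3)/\epsilon_r$. In this sense Theorem~\ref{th:ball} says that the static permittivity of the interacting electron gas is infinite at almost every density. It does so without knowing whether the gas is a fluid or a crystal.
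\end{remark}

Theorem~\ref{th:ball} tests the charge on the scale of the sample. The next result applies at every scale, however large the sample is. Fix $\zeta\in C^\infty_c(B_2)$ with $\zeta=1$ on $B_1$, and put $\cQ(R)=\int\zeta(x/R)\,q^\nu(dx)$. Let $b\in C^3(\R^3)$ be a background density such that
\begin{equation}\label{eq:symbol}
z\le b\le Z,\qquad |\partial^\alpha b(x)|\le Z|x|^{-|\alpha|}\quad\mbox{for }1\le|\alpha|\le3 .
\end{equation}
The main example is a constant. We set $t_0=z/(2\|\Delta\zeta\|_{L^\infty})$.

\begin{thm}\label{th:scales}
Let $\nu$ be a defect supported in $B_{R_0/2}$, with $R_0\ge1$. The constants below are independent of $\Lambda$, $R$ and $j$.
\begin{enumerate}
\item Let $R\ge R_0$ and $B_{3R}\subset\Omega$. For the hosts $m=\big(b+t\,(\Delta\zeta)(\cdot/R)\big)\1_\Lambda$,
\begin{equation}\label{eq:shell}
\int_{-t_0}^{t_0}|\cQ(R)|^2\,dt\le\frac CR .
\end{equation}
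\item Let $0<a<1$ and $0<\varepsilon\le t_0/2$, and let $(\omega_j)_{j\ge0}$ be independent and uniform on $[-1,1]$. For the host
$$
m=\Big(b+\varepsilon\sum_{j\ge0}2^{-aj}\omega_j\,(\Delta\zeta)(2^{-j}\cdot)\Big)\1_\Lambda
$$
we have $\E\,|\cQ(2^j)|^2\le C\varepsilon^{-1}2^{-(1-a)j}$ whenever $2^j\ge R_0$ and $B_{3\cdot2^j}\subset\Omega$. For almost every $\omega$ there is a sequence of cubes exhausting $\R^3$ along which $\rho^\nu-\rho^0$ converges vaguely to a measure $\delta\rho$ such that
$$
\lim_{j\to\infty}\int\zeta(2^{-j}x)\,\delta\rho(dx)=\nu(\R^3).
$$
\end{enumerate}
\end{thm}

The modulation in the second statement is $O(\varepsilon|x|^{-a})$, and each of its terms has zero total charge.

\section{Proofs}
\label{sec:proofs}

We take $\kappa=1$, which affects only the constants. We write $H[\cdot,\cdot]$ and $H[\cdot]$ for the form of $H$, and $a^\dagger,a$ for the creation and annihilation operators. Spin variables are left implicit. In Sections~\ref{sec:prelim}--\ref{sec:end}, the constants $c,C>0$ depend only on $T,Z,\gamma$.

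\subsection{Preliminary results}
\label{sec:prelim}

The first lemma is a linearized form of the energy-entropy balance inequality~\cite[Section~5.3]{BR}. It will be used for operators $A$ that add or remove one electron, preserve the form domain, and grow at most exponentially with $N$. Set
$$
\cE(A)=\sum_kp_k\big(H[A\Psi_k]-E_k\|A\Psi_k\|^2\big).
$$

\begin{lem}\label{lem:EEB}
For every $s\ge0$,
$$
\cE(A)\ge-s\av{A^*A}-Te^{-s/T}\av{AA^*},
$$
where the last term is absent if $T=0$.
\end{lem}

\begin{proof}
Completing the $\Psi_k$ to an eigenbasis, we have $\cE(A)=\sum_{k,l}p_k(E_l-E_k)|\langle\Psi_l,A\Psi_k\rangle|^2$. This is non-negative if $T=0$. If $T>0$, apply $x\ge-s-Te^{-(s+x)/T}$ to $x=E_l-E_k$, and use $p_ke^{-x/T}=p_l$.
\end{proof}

Let $|t|\le1$ and $f=e^{t\psi(0)/2}$. This is a constant times $\prod_je^{-th(x_j)/2}$. Therefore $fa^\dagger(u)=a^\dagger(ue^{-th/2})f$ and $fa(u)=a(ue^{th/2})f$. As $h$ is bounded,
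\begin{equation}\label{eq:AA}
\av{AA^*}\le C\|u\|_{L^2}^2\av{f^2}\qquad\mbox{for }A=a^\dagger(u)f\mbox{ and for }A=a(u)f .
\end{equation}

We next express local numbers of electrons in terms of the potential. Let $\theta$ be the probability density proportional to $(1+|x|^2)^{-3}$, let $\theta_0=5^{-3}\eta(\cdot/5)$, and set
$$
k=h-\theta\star h,\qquad k_0=h-\theta_0\star h .
$$
By Newton's theorem, $(v-\theta\star v)(x)=\int_{|y|>|x|}\theta(y)(|x|^{-1}-|y|^{-1})\,dy$, and likewise for $\theta_0$. Hence $k$ is comparable to $(1+|x|)^{-4}$, while $k_0$ is continuous, positive on $B_6$ and zero elsewhere. For every configuration of the electrons,
\begin{equation}\label{eq:count}
k\star n=k\star m+\theta\star\psi-\psi,\qquad k_0\star n=k_0\star m+\theta_0\star\psi-\psi .
\end{equation}

The remaining local statements are written around the origin. They hold around any point, since the position of the origin relative to the cells plays no role. Let
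$$
U=\max(-\psi(0),0),\qquad Y=1+(\theta\star\psi_+)(0).
$$

\begin{lem}\label{lem:harnack}
For every configuration of the electrons,
\begin{gather}
n(B_7)+n(|\nabla h|^2)\le C\,n(k)\le C(U+Y),\label{eq:nUY}\\
-\psi(x)\ge cU-CY\quad\mbox{for all }x\in B_7.\label{eq:harnack}
\end{gather}
\end{lem}

\begin{proof}
The first line follows from~\eqref{eq:count}, from $|\nabla h|^2\le Ck$ and from $k\star m\le C$.

For the second line, choose $r\in[9,10]$ such that $\int_{\partial B_r}\psi_+\le\int_{B_{10}}\psi_+\le CY$. Let $G_r$ and $P_r$ be the Green function of $-\Delta/(4\pi)$ and the Poisson kernel of $B_r$, and set
$$
I(x)=\int_{B_r}G_r(x,\cdot)\,\eta\star n+\int_{\partial B_r}P_r(x,\cdot)\,(-\psi)_+\ \ge0 .
$$
We have $\Delta\psi=4\pi\,\eta\star(n-m)$ and $\eta\star m\le C$. The representation formula for $-\psi$ thus gives $|\psi+I|\le CY$ on $B_7$.

It remains to see that $I(x)\ge cI(0)$ on $B_7$. We have $P_r(x,\cdot)\ge cP_r(0,\cdot)$, and $G_r(x,y)\ge cG_r(0,y)$ for $|y|\ge1/2$. This treats the boundary term and the electrons with $|x_j|\ge3/2$. Each of the other electrons contributes at least $c$ to $I(x)$ and at most $C$ to $I(0)$. Since $I(0)\ge U-CY$, the lemma follows.
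\end{proof}

\begin{lem}\label{lem:tilt}
Let $t\in\R$ and $M=\sup_y\av{e^{t\psi(y)}}$, and suppose that $M>1$. Then the supremum is attained at a point $y_0$ such that $B_3(y_0)$ contains a cell of $\Lambda$. With $f=e^{t\psi(y_0)/2}$, the state $\av{\,\cdot\,}_*=M^{-1}\av{f\cdot f}$ satisfies, for all $y$,
\begin{equation}\label{eq:tilt}
t\av{\psi(y)-\psi(y_0)}_*\le0,\qquad \av{\big(t\psi(y)-t\psi(y_0)\big)_+}_*\le1 .
\end{equation}
\end{lem}

\begin{proof}
The function $y\mapsto\av{e^{t\psi(y)}}$ is continuous and tends to $1$ at infinity. Where ${\rm dist}(y,\Omega)>1$ it is subharmonic, because $\psi$ is harmonic there. Its maximum is therefore attained within distance $1$ of $\Omega$, and $1+\sqrt3<3$. Maximality means that $\av{e^{t\psi(y)-t\psi(y_0)}}_*\le1$. We conclude by Jensen's inequality and by $x_+\le e^x$.
\end{proof}

\subsection{Upper bound on the potential}

We prove, by adding an electron, that
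\begin{equation}\label{eq:upper}
M:=\sup_y\av{e^{\psi(y)}}\le C .
\end{equation}
We may assume that $M>1$. Apply Lemma~\ref{lem:tilt} with $t=1$, take $y_0$ as the origin, and let $B=B_6$. By~\eqref{eq:count} and~\eqref{eq:tilt} we have $\av{n(k)}_*\le C$. Hence
\begin{equation}\label{eq:nstar}
\av{n(B)+n(|\nabla h|^2)}_*\le C .
\end{equation}
Take $J$ orthonormal functions in $C^\infty_c$ of the interior of a cell of $\Lambda$ lying in $B_3$. They are translates of a fixed family, and $J$ is a fixed integer larger than twice the constant in~\eqref{eq:nstar}. Their occupation numbers add up to at most $n(B)$. So one of them, called $u$, satisfies
\begin{equation}\label{eq:free}
\av{O}_*\ge1/2,\qquad\mbox{where } O=a(u)a^\dagger(u)=1-a^\dagger(u)a(u).
\end{equation}

We compute $\cE(A)$ for $A=a^\dagger(u)f$. Let $D=\nabla h\cdot\nabla+\frac12\Delta h$. This operator is antisymmetric, and $\dG(D)=\sum_jD_j$ denotes its second quantization. The function $\Xi=f\Psi_k$ solves
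$$
(H-E_k)\Xi=\big(\dG(D)+\tfrac14n(|\nabla h|^2)\big)\Xi .
$$
Next, let $\po=v\star\big((m-n)\1_{\R^3\setminus B}\big)$. On the form domain, $H[\Phi,a^\dagger(u)\Xi]=H[a(u)\Phi,\Xi]+\langle\Phi,\cK\Xi\rangle$, where
\begin{equation}\label{eq:comm}
\cK=a^\dagger\big((-\Delta+W-V_{m\1_B})u\big)-\int_Ba^\dagger(x)\,a^\dagger\big(u\,v(\cdot-x)\big)\,a(x)\,dx-a^\dagger(u\po).
\end{equation}
To read the last term, factor the Fock space into the parts inside and outside $B$. For each configuration outside $B$, $\po$ is a fixed harmonic function on $B$, and $a^\dagger(u\po)$ is an ordinary creation operator on the inner factor. Taking $\Phi=a^\dagger(u)\Xi$, we find
\begin{equation}\label{eq:EA}
M^{-1}\cE(A)={\rm Re}\av{O\,\dG(D)+\tfrac14O\,n(|\nabla h|^2)+a(u)\cK}_* .
\end{equation}

The first term equals $\frac12\av{[O,\dG(D)]}_*$, which is at most $\|Du\|_{L^2}\le C$. For $F=|\nabla h|^2$ we have
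$$
O\,n(F)=n(F)-a^\dagger(u)\,n(F)\,a(u)-a^\dagger(u)\,a(Fu),
$$
so the second term is at most $C$ by~\eqref{eq:nstar}. The first operator in~\eqref{eq:comm} has norm at most $C$, since $W$ and $V_{m\1_B}$ are bounded in $L^2(B)$. For the second one we use $\sup_x\|u\,v(\cdot-x)\|_{L^2}\le C$. By the Cauchy-Schwarz inequality, its matrix element between $\Phi$ and $\Xi$ is at most
$$
C\langle\Phi,n(B)\Phi\rangle^{1/2}\langle\Xi,n(B)\Xi\rangle^{1/2}\le C\langle\Xi,(1+n(B))\Xi\rangle .
$$
Its contribution to~\eqref{eq:EA} is thus at most $C$.

For the last operator in~\eqref{eq:comm}, we use $0\le O\le1$. For each outer configuration,
\begin{equation}\label{eq:out}
{\rm Re}\;a(u)a^\dagger(u\po)\ge O\log M-\big(\log M-\po(0)\big)_+-\sup_{B_3}|\po-\po(0)| .
\end{equation}
On $B_5$ we have $\psi-\po=h\star((m-n)\1_B)$, hence $|\psi-\po|\le C(1+n(B))$. Moreover
$$
\av{(\log M-\psi(0))_+}_*\le M\av{e^{-\psi(0)}}_*=1 .
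$$
So the second term on the right of~\eqref{eq:out} has bounded expectation. As $\po-\po(0)$ is harmonic with mean zero on $B_5$,
$$
\sup_{B_3}|\po-\po(0)|\le C\int_{B_5}|\po-\po(0)|=2C\int_{B_5}\big(\po-\po(0)\big)_+ .
$$
The expectation of the right side is bounded, by~\eqref{eq:tilt} and~\eqref{eq:nstar}.

Together with~\eqref{eq:free}, these estimates give $M^{-1}\cE(A)\le C-\frac12\log M$. On the other hand, Lemma~\ref{lem:EEB} with $s=0$ and~\eqref{eq:AA} give $M^{-1}\cE(A)\ge-C$. This proves~\eqref{eq:upper}. By Jensen's inequality it follows that, around any point,
\begin{equation}\label{eq:Y}
\av{e^Y}\le C .
\end{equation}

\subsection{Lower bound on the potential}

We now remove an electron. Set $\beta=z^{-\gamma/2}\ge1$ and fix an integer $\ell$ with $(\ell-2)\gamma/2\ge1$. Let $g=g_0^\ell$, where $g_0\in C^\infty_c(B_7)$, $0\le g_0\le1$ and $g_0=1$ on $B_6$. For $0\le\lambda\le1$, let $f=e^{-\lambda\psi(0)/2}$ and
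$$
n_g=n(g^2),\qquad P_g=\sum_{i\ne j}g(x_i)^2v_0(x_i-x_j),\qquad
\cT_g=\sum_kp_k\sum_i\big\|\nabla_i\big(g(x_i)f\Psi_k\big)\big\|^2 .
$$

\begin{lem}\label{lem:removal}
There are $\lambda_0,c_1,C_1>0$ such that, for $0\le\lambda\le\lambda_0$ and for any choice of the origin,
\begin{equation}\label{eq:removal}
\tfrac12\cT_g+\av{f^2P_g}+\av{f^2n_g\big(c_1U-C_1(Y+\beta)\big)}\le C_1z\av{f^2}.
\end{equation}
\end{lem}

\begin{proof}
Let $(u_\alpha,e_\alpha)$ be an orthonormal eigenbasis of the Dirichlet Laplacian on $\Omega\cap B_7$, and let $A_\alpha=a(gu_\alpha)f$. If $\Psi_k$ has $N$ electrons, the functions $A_\alpha\Psi_k$ are the coefficients of $\Theta=\sqrt N\,g(x_1)f\Psi_k$ in the basis $u_\alpha(x_1)$. Parseval's identity gives
$$
\sum_\alpha\av{A_\alpha^*A_\alpha}=\av{f^2n_g},\qquad \sum_\alpha e_\alpha\av{A_\alpha^*A_\alpha}=\cT_g .
$$
It also shows that $\sum_\alpha H[A_\alpha\Psi_k]$ is the energy of $\Theta$ in the variables $x_2,\dots,x_N$. The energy of $\Theta$ in all the variables is given by the localization formula
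$$
H[\Theta]-E_k\|\Theta\|^2=N\int|\nabla(g(x_1)f)|^2|\Psi_k|^2,
$$
where $\nabla$ is the gradient in $\R^{3N}$. The potential felt by the $i$th electron is
$$
W(x_i)-V_m(x_i)+\sum_{j\ne i}v(x_i-x_j)=\widetilde W(x_i)-\psi(x_i)+\sum_{j\ne i}v_0(x_i-x_j),
$$
with $\widetilde W=W-v_0\star m-h(0)$. Subtracting the terms that involve $x_1$, we obtain
\begin{equation}\label{eq:sumE}
\sum_\alpha\cE(A_\alpha)=\Big\langle\sum_i|\nabla(g(x_i)f)|^2\Big\rangle-\cT_g-\av{f^2P_g}-\av{f^2\,n\big(g^2(\widetilde W-\psi)\big)}.
\end{equation}

Apply Lemma~\ref{lem:EEB} to $A_\alpha$ with $s=e_\alpha/4+T\log(1/z)$. When $T>0$, domain monotonicity gives $\sum_\alpha e^{-e_\alpha/(4T)}\le C$. Using~\eqref{eq:AA} and $\log(1/z)\le C\beta$, we get
\begin{equation}\label{eq:sumE2}
\sum_\alpha\cE(A_\alpha)\ge-\tfrac14\cT_g-C\beta\av{f^2n_g}-Cz\av{f^2}.
\end{equation}
Since $\widetilde W$ is bounded in $L^2(B_7)$, we have $|\langle f^2n(g^2\widetilde W)\rangle|\le\frac14\cT_g+C\av{f^2n_g}$. By~\eqref{eq:harnack}, we have $-n(g^2\psi)\ge n_g(cU-CY)$.

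It remains to bound the localization error. By~\eqref{eq:nUY},
$$
\sum_i|\nabla(g(x_i)f)|^2\le2f^2n(|\nabla g|^2)+C\lambda^2f^2n_g(U+Y).
$$
For any $S>0$ we have $|\nabla g|^2\le Cg^{2-2/\ell}\le C(Sg^2+S^{1-\ell}\1_{B_7})$. Choose $S=\delta(U+Y)+\beta$, with $\delta>0$. Then~\eqref{eq:nUY} gives $S^{1-\ell}n(B_7)\le C\delta^{-1}\beta^{2-\ell}\le C\delta^{-1}z$, so that
$$
n(|\nabla g|^2)\le C\big(\delta(U+Y)+\beta\big)n_g+C\delta^{-1}z .
$$
Insert these bounds in~\eqref{eq:sumE} and~\eqref{eq:sumE2}. For $\delta$ and $\lambda_0$ small enough, the error terms containing $U$ are absorbed by $c\av{f^2n_gU}$, and~\eqref{eq:removal} follows.
\end{proof}

We claim that, for a suitable fixed $\lambda\in(0,\lambda_0]$,
\begin{equation}\label{eq:lower}
M:=\sup_y\av{e^{-\lambda\psi(y)}}\le e^{C\beta}.
\end{equation}
Assume that $M>1$, apply Lemma~\ref{lem:tilt} with $t=-\lambda$, and take $y_0$ as the origin. Now~\eqref{eq:count} and~\eqref{eq:tilt} give $\av{n(k_0)}_*\ge\int k_0\,dm\ge cz$, because $B_3$ contains a cell of $\Lambda$. Since $k_0\le Cg^2$, we have $\av{n_g}_*\ge c_2z$. With $C_2=(C_1+1)/c_2$, inequality~\eqref{eq:removal} then yields
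$$
\av{n_g\big(C_1(Y+\beta)+C_2-c_1U\big)}_*\ge C_2c_2z-C_1z=z .
$$
Where the bracket is positive, $U\le C_3(Y+\beta)$, and hence $n_g\le C(Y+\beta)$ by~\eqref{eq:nUY}. Since $f^2\le e^{\lambda U}$, it follows that
$$
zM\le C\av{(Y+\beta)^2e^{\lambda C_3(Y+\beta)}} .
$$
The constant $C_3$ does not depend on $\lambda$. Take $\lambda=\min(\lambda_0,1/(2C_3))$. By~\eqref{eq:Y} the right side is at most $Ce^\beta$, which proves~\eqref{eq:lower}.

\subsection{End of the proof of Proposition~\ref{prop:bounds}}
\label{sec:end}

Take the point $y$ as the origin. By~\eqref{eq:upper} and~\eqref{eq:lower} we have $\av{e^{\lambda|\psi(0)|}}\le e^{C\beta}$, and Chebyshev's inequality gives $\av{\psi(0)^2}\le C\beta^2$. By~\eqref{eq:nUY} and~\eqref{eq:Y}, also $\av{n(B_7)^2}\le C\beta^2$. Lemma~\ref{lem:removal} with $\lambda=0$ now gives
$$
\tfrac12\cT_g+\av{P_g}\le C\av{n_g(Y+\beta)}+C\le C\beta^2 .
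$$
Since $\cT(0)\le\cT_g$ and $P(0)\le P_g+Cn(B_7)^2$, this proves~\eqref{eq:b1}.

For~\eqref{eq:b2}, write $h\star m-V_\rho=\av\psi-v_0\star\rho$. As $v_0\in L^2(\R^3)$, we have $v_0\star\rho(0)\le C(\cT_g+\av{n_g})\le C\beta^2$. Finally, $V_{m-n}=\psi+v_0\star(m-n)$, and the $L^2(B_1)$ norm of the last term is at most $C(1+n(B_2))$. \qed

\subsection{Proof of Theorem~\ref{th:crystal}}

From now on the constants may also depend on $\mu$ and, except in the proof of Theorem~\ref{th:ball}, on $z$. Let $m_1=\varepsilon\sum_k\omega_k\chi_k$ and
$$
X(\omega)=G^\nu(m)-G^0(m)+\int\big(h\star(m_0\1_\Lambda)+V_{m_1}\big)\,d\nu .
$$
Only finitely many $\omega_k$ enter $X$. Since $v_0\star m_1$ is bounded, \eqref{eq:formation} gives $|X|\le C\|\nu\|$ for all $\omega$.

The Hamiltonian is affine in $\omega_k$, so $G^\nu$ is a finite concave function of $\omega_k\in\R$. Wherever it is differentiable, the variational principle~\eqref{eq:G} shows that its derivative is $-\varepsilon\int V_{\chi_k}\rho^\nu$, for any equilibrium state. The same holds for $G^0$. Thus $X$ is Lipschitz in $\omega_k$ and, almost everywhere,
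$$
\frac{\partial X}{\partial\omega_k}=\varepsilon\int V_{\chi_k}\,dq^\nu=\varepsilon\int\chi_k\Phi^\nu .
$$
Let $S_k=-(w'/w)(\omega_k)$. These variables are independent and centred, with variance $I_w=4\|(\sqrt w)'\|_{L^2}^2$. An integration by parts in $\omega_k$ gives
$$
\varepsilon\int\chi_k\,\E\,\Phi^\nu=\E(XS_k).
$$
By Bessel's inequality, $\sum_k|\E(XS_k)|^2\le I_w\,\E X^2\le C\|\nu\|^2$. This is~\eqref{eq:l2}.

For the second statement let $F=\Delta\zeta$. Poisson's equation gives
$$
\int\zeta(x/R)\,\E\,q^\nu(dx)=-\frac1{4\pi R^2}\int F(x/R)\,\E\,\Phi^\nu(x)\,dx .
$$
Our choice of $\chi$ satisfies $\sum_k\chi(x-k)=1$ and $\sum_kk\,\chi(x-k)=x$. By Taylor's formula,
$$
F(x/R)=\sum_kF(k/R)\chi_k(x)+e_R(x),\qquad |e_R|\le CR^{-2}\1_{B_{2R}} .
$$
By~\eqref{eq:l2} and the Cauchy-Schwarz inequality, the sum contributes at most $CR^{-2}R^{3/2}\varepsilon^{-1}$. By~\eqref{eq:formation}, the $L^1$ norm of $\Phi^\nu$ on any unit ball is at most $C$, so $e_R$ contributes at most $CR^{-1}$. This proves~\eqref{eq:neutral}.

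The densities have locally bounded masses by~\eqref{eq:b1}, so vague limits exist. Estimate~\eqref{eq:neutral} passes to any such limit for every $R\ge2$, and the third statement follows. \qed

\subsection{Deformations of the background}

The proofs for the electron gas rest on the following lemma. It concerns a family of hosts $m=b_t$ indexed by a compact interval $I$ of length at most $Z$. Let $R\ge1$ with $B_{3R}\subset\Omega$. We make four assumptions.
\begin{itemize}
\item[(a)] The $b_t$ are functions on $\Lambda$ with $0\le b_t\le Z$, and $t\mapsto V_{b_t}$ is $C^1$ with values in the bounded continuous functions.
\item[(b)] The family is transported by a $C^3$ vector field $\xi_t(x)$: its flow $\tau_s$ from time $t$ to time $t+s$ pushes $b_t\,dx$ forward to $b_{t+s}\,dx$. The field is supported in a fixed closed set $\Sigma\subset\overline{B_{2R}}$, vanishes at the origin, and satisfies $|\partial_t^j\partial_x^\alpha\xi|\le ZR^{1-|\alpha|}$ for $j+|\alpha|\le3$.
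\item[(c)] The potential $V_\nu$ is $C^2$ near $\Sigma\setminus\{0\}$, and $|\nabla^jV_\nu|\le Z|x|^{-1-j}$ on that set for $j=1,2$.
\item[(d)] For $m=b_t$, with and without the defect, the left sides of~\eqref{eq:b1} and~\eqref{eq:b2} are at most $\cB$, where $\cB\ge1$.
\end{itemize}

\begin{lem}\label{lem:deform}
Under these assumptions, with $C$ depending only on $Z$,
$$
\int_I\Big|\int\partial_tV_{b_t}\,dq^\nu\Big|^2dt\le CR^3\cB^2 .
$$
\end{lem}

\begin{proof}
Adding the energy of the background, we define
$$
F_\nu(t)=G^\nu(b_t)+\frac12\int b_tV_{b_t}+\int b_tV_\nu .
$$
We first show that, with $A=CR^3\cB$,
\begin{equation}\label{eq:semi}
F_\nu\mbox{ is $A$-Lipschitz on $I$, and }t\mapsto F_\nu(t)-At^2/2\mbox{ is concave.}
\end{equation}

Fix $t$ and an equilibrium state $\Gamma$ for $b_t$. Let $J_s=\det D\tau_s$. Rescaling by $R$ and differentiating the flow, we obtain, for $0\le j\le2$,
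\begin{equation}\label{eq:flow}
|\tau_sx-\tau_sy|\ge c|x-y|,\qquad |\partial_s^jD\tau_s|\le C,\qquad |\partial_s^jD^2\tau_s|\le C/R .
\end{equation}
The formula $(\mathcal U_su)(\tau_sx)=J_s(x)^{-1/2}u(x)$ defines a unitary operator that preserves $H^1_0(\Omega)$. Apply it to every electron of $\Gamma$, and use the result as a trial state for the background $b_{t+s}$. This gives $F_\nu(t+s)\le e(s)$ and $F_\nu(t)=e(0)$, where $e(s)$ is the total free energy of the trial state. The entropy and the number of electrons do not depend on $s$. The whole charge $\sigma=b_t-n$ is transported by $\tau_s$. Hence, up to a constant,
$$
e(s)=e_{\rm kin}(s)+\Big\langle\int V_\nu(\tau_sx)\,\sigma(dx)\Big\rangle+\frac12\Big\langle\iint_{x\ne y}v(\tau_sx-\tau_sy)\,\sigma(dx)\,\sigma(dy)\Big\rangle .
$$
To prove~\eqref{eq:semi} it suffices to show that $|e'|,|e''|\le A$ whenever $t+s\in I$. Let $j\in\{1,2\}$. The bounds below also justify differentiation under the integrals.

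\smallskip
\emph{Kinetic energy.} We have
$$
\int|\nabla\mathcal U_su|^2=\int\big|(D\tau_s)^{-\top}\big(\nabla u-\tfrac12u\nabla\log J_s\big)\big|^2 .
$$
By~\eqref{eq:flow}, its $j$th derivative in $s$ is bounded by $C\int_{B_{2R}}(|\nabla u|^2+|u|^2)$. Summing over the electrons and using (d), we get $|e_{\rm kin}^{(j)}|\le CR^3\cB$.

\smallskip
\emph{Interaction with the defect.} The flow fixes the origin and preserves $\Sigma$. So (c) and~\eqref{eq:flow} give $|\partial_s^jV_\nu(\tau_sx)|\le C|x|^{-1}\1_\Sigma(x)$. Now $\int_{B_{2R}}(b_t+\rho)/|x|\le CR^3\cB$ by (d), where the singularity at the origin is controlled by the local kinetic energy.

\smallskip
\emph{Coulomb energy.} Let $K(x,y)=\partial_s^jv(\tau_sx-\tau_sy)$. It vanishes unless $x$ or $y$ lies in $\Sigma$. By~\eqref{eq:flow}, for $|x|,|y|\le3R$,
\begin{equation}\label{eq:kernel}
|\partial_x^\alpha\partial_y^{\alpha'}K(x,y)|\le C|x-y|^{-1-|\alpha|-|\alpha'|}\qquad(|\alpha|,|\alpha'|\le2).
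\end{equation}
Let $K^\flat=\vartheta(x-y)K$, where $\vartheta$ is smooth, vanishes on $B_{1/2}$ and equals $1$ outside $B_1$. The difference $K-K^\flat$ is supported where $|x|,|y|\le3R$ and $|x-y|\le1$, and is bounded by $C/|x-y|$. By the bounds on $P$ and on the local number of electrons, it contributes at most $CR^3\cB$.

If $|x|>2R+1$, then $\Delta_xK^\flat(x,y)=0$ for every $y$. Indeed $\tau_s$ is the identity near $x$, so $K$ is harmonic in $x$ when $|x-y|>1$, and $K$ vanishes near $(x,y)$ when $|x-y|\le1$. The same holds with $x$ and $y$ exchanged. So $\Delta_x\Delta_yK^\flat$ is supported where $|x|,|y|\le3R$, and~\eqref{eq:kernel} bounds it by $C(1+|x-y|)^{-5}$. The functions $K^\flat(\cdot,y)$ and $\Delta_xK^\flat(x,\cdot)$ tend to zero at infinity, so they can be recovered from their Laplacians by convolution with $-v/(4\pi)$. This gives
$$
\Big|\iint K^\flat\,d\sigma\,d\sigma\Big|=\frac1{16\pi^2}\Big|\iint\Delta_x\Delta_yK^\flat(x,y)\,V_\sigma(x)V_\sigma(y)\,dx\,dy\Big|\le C\int_{B_{3R}}V_\sigma^2 .
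$$
The expectation of the right side is at most $CR^3\cB$ by (d). This completes the proof of~\eqref{eq:semi}. The same argument applies to $F_0$.

\smallskip
Now let $X=F_\nu-F_0=G^\nu(b_t)-G^0(b_t)+\int V_{b_t}\,d\nu$. The argument for~\eqref{eq:formation}, together with (d), gives $|X|\le C\cB$. By~\eqref{eq:semi} we have $|X'|\le2A$, and $X'$ has total variation at most $CA$ on $I$. Integrating by parts,
$$
\int_I|X'|^2\,dt\le\|X\|_{L^\infty}\big(2\|X'\|_{L^\infty}+{\rm Var}_I(X')\big)\le C\cB A .
$$
Finally, \eqref{eq:G} gives $G^\nu(b_{t+s})\le G^\nu(b_t)-\int(V_{b_{t+s}}-V_{b_t})\rho^\nu$ for $s$ of either sign. So $\frac d{dt}G^\nu(b_t)=-\int\partial_tV_{b_t}\,\rho^\nu$ almost everywhere, and likewise for $G^0$. Therefore $X'=\int\partial_tV_{b_t}\,dq^\nu$ almost everywhere.
\end{proof}

\subsection{Proof of Theorem~\ref{th:ball}}

Let $R=r_2\cZ^{1/3}$ and $t=\log(r/r_2)\in I=[\log(r_1/r_2),0]$. Let $b_t$ be the uniform charge $\cZ$ on the ball of radius $R_t=e^tR$. Its potential is $\cZ(3R_t^2-|x|^2)/(2R_t^3)$ inside the ball and $\cZ/|x|$ outside. Hence
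\begin{equation}\label{eq:BV}
\partial_tV_{b_t}(x)=-\frac{3\cZ}{2R_t}\Big(1-\frac{|x|^2}{R_t^2}\Big)_+ .
\end{equation}
The family is transported by $\xi(x)=x\,\zeta(x/R)$, where $\zeta\in C^\infty_c(B_2)$ equals $1$ on $B_1$. So (a), (b) and (c) hold with $\Sigma=\overline{B_{2R}}$ and a constant $Z$ independent of $\cZ$.

The host $b_t$ leaves some cells empty. To check (d), set $z=R^{-2}$ and observe that
$$
H(b_t,W)=H\big(b_t+z\1_\Lambda,\;W+zV_{\1_\Lambda}\big),\qquad \|zV_{\1_\Lambda}\|_{L^\infty}\le C .
$$
Proposition~\ref{prop:bounds} applies to the second pair. The potentials appearing in~\eqref{eq:b1} and~\eqref{eq:b2} for the two pairs differ by bounded functions. So (d) holds with $\cB=CR^{2\gamma}$, for any $\gamma>0$.

Since $\cZ/R_t\ge cR^2$, Lemma~\ref{lem:deform} and~\eqref{eq:BV} give
$$
R^4\int_I|\cQ_\cZ(r_2e^t)|^2\,dt\le CR^{3+4\gamma}.
$$
This is~\eqref{eq:ball}, with $\delta=4\gamma/3$. For $\delta<1/12$ the right side of~\eqref{eq:ball} is summable along $\cZ=j^4$, which gives the almost everywhere convergence. \qed

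\subsection{Proof of Theorem~\ref{th:scales}}

Let $b_t=\big(b+t\,(\Delta\zeta)(\cdot/R)\big)\1_\Lambda$ for $|t|\le t_0$. Then $b_t\ge z/2$ on $\Lambda$, and
$$
\partial_tV_{b_t}=-4\pi R^2\,\zeta(\cdot/R).
$$
The vector field
$$
\xi_t(x)=-\frac{R\,(\nabla\zeta)(x/R)}{b_t(x)}
$$
is supported in $\Sigma=\{R\le|x|\le2R\}$ and solves $\partial_tb_t+{\rm div}(b_t\xi_t)=0$. With a larger constant $Z$, assumption (b) follows from~\eqref{eq:symbol}, and (c) holds because $\nu$ is supported in $B_{R/2}$. By Proposition~\ref{prop:bounds}, (d) holds with $\cB=C$. Lemma~\ref{lem:deform} gives $R^4\int_{-t_0}^{t_0}|\cQ(R)|^2dt\le CR^3$, which is~\eqref{eq:shell}.

For the second statement, fix $j$ and all the $\omega_i$ with $i\ne j$. The terms of the modulation are supported in shells with disjoint interiors. So the background without its $j$th term satisfies~\eqref{eq:symbol}, with $z/2$ in place of $z$ and a larger fixed $Z$. The amplitude $t=\varepsilon2^{-aj}\omega_j$ lies in $[-t_0/2,t_0/2]$, and its law has density at most $2^{aj}/(2\varepsilon)$. Then~\eqref{eq:shell} with $R=2^j$ yields
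$$
\E\,|\cQ(2^j)|^2\le C\varepsilon^{-1}2^{-(1-a)j}.
$$

For $\Lambda=[-L,L)^3$, let $S_L$ be the sum of $|\cQ(2^j)|^2$ over all $j$ with $R_0\le2^j\le L/3$. We have shown that $\sup_L\E S_L<\infty$. By Fatou's lemma, $\liminf_{L\to\infty}S_L<\infty$ almost surely. For such an $\omega$, choose a subsequence along which $S_L$ is bounded. By~\eqref{eq:b1} we can refine it so that $\rho^\nu-\rho^0$ converges vaguely to some $\delta\rho$. Then
$$
\sum_{2^j\ge R_0}\Big|\nu(\R^3)-\int\zeta(2^{-j}x)\,\delta\rho(dx)\Big|^2<\infty,
$$
and the terms of this series tend to zero. \qed

\end{document}
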